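\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\XX}{\mathcal X}
\newcommand{\bn}{\mathbf n}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\row}{\mathsf R}
\newcommand{\col}{\mathsf C}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Passage Times among Five Points in the Directed Landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\LL$ be the directed landscape and let $p_0,\ldots,p_m$ be space-time points with increasing times. For $m\le4$ we give an explicit formula for
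\[
\mathbb P\bigl(\LL(p_i;p_j)\le r_{ij}\text{ for all }0\le i<j\le m\bigr).
\]
It is an absolutely convergent series of contour integrals of elementary functions. It describes passage times with different starting times and different ending times, and it contains as a marginal the joint law of any two passage times over nested or interlaced time intervals. We derive it as the $1{:}2{:}3$ scaling limit of an exact formula for inhomogeneous exponential last passage percolation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{directed landscape} of Dauvergne, Ortmann and Vir\'ag \cite{DOV} is the conjectured scaling limit of planar random metrics and growth models in the Kardar--Parisi--Zhang (KPZ) universality class. It is a random continuous function $\LL(p;q)$ of two space-time points, with $p$ earlier than $q$, and $\LL(p;q)$ is the largest weight of a path from $p$ to $q$. The GUE Tracy--Widom law, the Airy process and the KPZ fixed point \cite{BDJ,PS,MQR} are all marginals of it.

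Those three objects were found through exact formulas. The directed landscape was constructed by probabilistic arguments, and no formula for its general finite-dimensional distributions is known. In this paper we find one for the restriction of $\LL$ to any five points with distinct times.

\subsection{The directed landscape and previous results}
The known multi-time formulas follow a single growing interface. Johansson \cite{Joh19} computed the joint law of $\LL(p;q_1)$ and $\LL(p;q_2)$. After work of Baik and Liu on the periodic model \cite{BL}, Johansson and Rahman \cite{JR} and Liu \cite{Liu} treated any number of endpoints $q_i$, still with one starting point $p$. The starting point has since been replaced by a flat, Brownian or compactly supported initial profile \cite{Liu,Rah,LL}. Liu \cite{LiuGeo} also found the joint law of the position of a geodesic at one time and the weights of its two parts.

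Much less is known for several starting points. Shift invariance \cite{BGW,Dau} reduces certain crossing configurations to the case of one starting point. For one initial and one final time, $\LL$ is the Airy sheet, which can be described through last passage identities \cite{DOV,DS}. The whole law of $\LL$ is characterized by its KPZ fixed point marginals and its metric structure \cite{DZ}, but this does not produce a formula. To our knowledge, no formula was available even for two passage times with four distinct endpoint times and overlapping time intervals.

Write $p_i=(\xi_i,\tau_i)$, where $\xi_i$ is the position and $\tau_i$ is the time. Let $\Gamma_i=\{i+1+se^{\pm\ii\pi/3}:s\ge0\}$, oriented upward, and let $-\Gamma_i$ be its image under $w\mapsto-w$, oriented downward. Our series is indexed by arrays $\bn=(n^{\pm}_{ij})_{0\le i<j\le m}$ of nonnegative integers. The term $\bn$ has $|\bn|=\sum n_{ij}^\pm$ variables $w_a$. Each variable has a type $(\eps_a,i_a,j_a)$, and $n^{\pm}_{ij}$ of them have type $(\pm1,i,j)$. We put $\bn!=\prod n^\pm_{ij}!$.

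\begin{theorem}\label{thm:main}
Let $1\le m\le4$, let $\tau_0<\cdots<\tau_m$, and let $\xi_i,r_{ij}\in\mathbb R$. Then
\begin{multline}\label{eq:main}
\mathbb P\bigl(\LL(p_i;p_j)\le r_{ij},\ 0\le i<j\le m\bigr)\\
=\sum_{\bn}\frac1{\bn!}\int\Psi_{\bn}(w)\prod_a
e^{\eps_a[(\tau_{j_a}-\tau_{i_a})w_a^3/3+(\xi_{j_a}-\xi_{i_a})w_a^2]}\frac{dw_a}{2\pi\ii},
\end{multline}
where $w_a$ runs over $\eps_a\Gamma_{i_a}$. The function $\Psi_\bn$, defined in \eqref{eq:Psi}, is a finite sum of rational functions times exponentials of linear forms. It depends on the $r_{ij}$ but not on the points. There are $c,C>0$ such that the absolute values of the terms with $|\bn|=n$ add up to at most $Ce^{-cn^2}$.
\end{theorem}

For $m=4$ this is the joint law of ten passage times. The case $m=3$ already includes the nested pair $\LL(p_0;p_3),\LL(p_1;p_2)$ and the interlaced pair $\LL(p_0;p_2),\LL(p_1;p_3)$. As usual, marginals are obtained by sending thresholds to infinity in the sum of the series, and configurations with equal times are obtained by continuity.

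The terms of \eqref{eq:main} make sense for every $m$, and the hypothesis $m\le4$ enters through one inequality, in Lemma~\ref{lem:degree}. We do not know whether the series converges for six or more points; see Remark~\ref{rem:six}.

\subsection{The $1{:}2{:}3$ scaling limit}
We approach $\LL$ through the following theorem. Let $G(\cdot\,;\cdot)$ be the last passage time on $\Z^2$ with independent exponential weights of mean one, and put $(\xi,\tau)_L=(\lfloor\tau L^3/2+2\xi L^2\rfloor,\lfloor\tau L^3/2\rfloor)$.

\begin{theorem}[Dauvergne and Vir\'ag \cite{DV}]\label{thm:DV}
As $L\to\infty$,
\[
\frac{G\bigl((\xi,\tau)_L;(\xi',\tau')_L\bigr)}{2L}-(\tau'-\tau)L^2-2(\xi'-\xi)L\longrightarrow\LL(\xi,\tau;\xi',\tau')
\]
in law, for the topology of uniform convergence on compact subsets of $\{\tau<\tau'\}$.
\end{theorem}

\subsection{Method and organization of the paper}
The single-source formulas start from a determinantal transition probability \cite{Sch,Joh10}. We have no such determinant for several coupled sources, so we study how the distribution function depends on the thresholds and on the row and column parameters.

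Section~\ref{sec:finite} treats the finite model, for every $m$. The notation and the finite formula are in Section~\ref{sec:notation}. In Section~\ref{sec:expansion} we show that the distribution function is a finite sum of exponentials in the thresholds. The basic observation is that the operator which adds a row has a local inverse. In Section~\ref{sec:coefficients} we find the poles of the coefficients and the relations between them. In Section~\ref{sec:verification} we verify the contour formula by a uniqueness argument. Its nested contours and Cauchy determinants resemble those of \cite{BL,Liu}.

Section~\ref{sec:limit} contains the scaling limit. For a term with $n$ variables, the Cauchy determinants and the cubic exponentials give a factor $e^{-cn^2}$, while a direct estimate of the remaining factor gives only $e^{Cn^2}$. In Section~\ref{sec:bounds} we improve the latter to $e^{o(n^2)}$ by interpolation, and in Section~\ref{sec:convergence} we pass to the limit.

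\section{Solving the last passage model}\label{sec:finite}

\subsection{Notation and the main result}\label{sec:notation}
Fix $m\ge1$, real numbers $r_{ij}$ for $0\le i<j\le m$, and $R\ge\max(1,\max|r_{ij}|)$. A \emph{line} $a$ is a row ($\eps_a=1$) or a column ($\eps_a=-1$). It has a \emph{label} $l_a\in\{1,\ldots,m\}$ and a parameter $w_a\in\mathbb C$. Given a finite family of lines, arrange the rows from bottom to top and the columns from left to right so that the labels are nondecreasing. The cell in row $a$ and column $b$ has a weight $\omega_{ab}\ge0$. Let $G_{ij}$ be the largest weight of an up-right path in the rectangle formed by the lines with labels in $(i,j]$, and let $G_{ij}=0$ if this rectangle is empty.

We call $t=(t_0,\ldots,t_m)$ \emph{admissible} if all the gaps $t_l-t_{l-1}$ exceed $40mR$. For such $t$, let $\mathcal P(t)$ be the polytope $\{\omega\ge0:G_{ij}\le t_j-t_i+r_{ij}\text{ for all }i<j\}$, and set
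\begin{equation}\label{eq:F}
F(w,t)=\int_{\mathcal P(t)}\prod_{\text{cells }(a,b)}(w_a-w_b)e^{-(w_a-w_b)\omega_{ab}}\,d\omega_{ab}.
\end{equation}
This function is entire in $w$, and it vanishes when a row and a column have the same parameter. When the rates $w_a-w_b$ are positive, it is the joint distribution function of the $G_{ij}$ for independent exponential weights.

A \emph{pattern} $P$ declares each line $a$ inactive or gives it a \emph{state} $(i_a,j_a)$ with $0\le i_a<l_a\le j_a\le m$. In the second case $a$ is \emph{active at the levels} $I_a=\{i_a+1,\ldots,j_a\}$, and in the first case $I_a=\varnothing$. A pattern is \emph{balanced} if equally many rows and columns are active at each level.

\begin{proposition}\label{prop:expansion}
There are unique meromorphic functions $Z_P(w)$ such that, for all admissible $t$,
\begin{equation}\label{eq:expansion}
F(w,t)=\sum_{P}Z_P(w)\prod_{a\text{ active}}e^{-\eps_aw_a(t_{j_a}-t_{i_a})}.
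\end{equation}
They do not depend on the order of the lines with a given label, and they have the following properties.
\begin{enumerate}
\item[(a)] Adding an inactive line with sign $\eps$, label $l$ and parameter $z$ multiplies $Z_P$ by $\prod_{a:\,l\in I_a}(z-w_a)^{-\eps\eps_a}$.
\item[(b)] $Z_P=0$ if $P$ is not balanced. Also $Z_P=0$ if, at some level $j$, more than half of the active lines have label less than $j$, or more than half have label greater than $j$.
\end{enumerate}
\end{proposition}

By Brion's formula \cite{Bri}, the integral \eqref{eq:F} is a sum over the vertices of $\mathcal P(t)$. On an open set of $t$ where the combinatorial type is constant, the vertices are affine in $t$. Each contributes the value of the exponential at that vertex, times a function that is rational in $w$ and polynomial in $t$. One reads off $Z_P$ by collecting the terms with the appropriate dependence on $t$. Hence $Z_P$ is a finite sum of rational functions times exponentials of linear forms in $w$.

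For example, one row $u$ and one column $v$ in state $(0,1)$ give $Z_P=-e^{-(u-v)r_{01}}$. A row $u$ of label $1$ in state $(0,2)$, together with columns $v_1,v_2$ in states $(0,1),(1,2)$, gives
\[
Z_P=\frac{u-v_1}{v_2-v_1}\,e^{-(u-v_2)r_{02}-(v_2-v_1)r_{01}}.
\]

For an array $\bn$, let $P(\bn)$ be the pattern which has, for each variable $w_a$, one line with sign $\eps_a$, state $(i_a,j_a)$ and label $i_a+1$. Define
\begin{equation}\label{eq:Psi}
\Psi_\bn(w)=Z_{P(\bn)}(w)\prod_{\substack{a\ne b\\ i_b\le i_a<j_b}}(w_a-w_b)^{\eps_a\eps_b},
\end{equation}
where the product is over ordered pairs, and $\Psi_{\mathbf 0}=1$.

\begin{theorem}\label{thm:finite}
Let $C_0,\ldots,C_{m-1}$ be clockwise simple loops in the open right half-plane, with $C_{i+1}$ inside $C_i$. Take a family of lines $b$ with parameters $q_b$ such that every $\eps_bq_b$ lies inside $C_{m-1}$. For admissible $t$, put
\[
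f_l(w)=e^{-(t_l-t_{l-1})w}\prod_{b:\,l_b=l}(q_b-w)^{-\eps_b}.
\]
Then
\begin{equation}\label{eq:finite}
F(q,t)=\sum_\bn\frac1{\bn!}\oint\Psi_\bn(w)\prod_a\Bigl(\prod_{l=i_a+1}^{j_a}f_l(w_a)^{\eps_a}\Bigr)\frac{dw_a}{2\pi\ii},
\end{equation}
where $w_a$ runs over $\eps_aC_{i_a}$. A term vanishes if $|\bn|$ exceeds $m^2$ times the number of lines.
\end{theorem}

\subsection{Expansion in the thresholds}\label{sec:expansion}

\subsubsection{Overview of the argument}
We first work with geometric weights. Each row has a parameter $z\in(0,1)$, the $N$ columns have parameters $b_1,\ldots,b_N\in(0,1)$, and a weight equals $n\ge0$ with probability $(1-zb_k)(zb_k)^n$. The numbers $t_i,r_{ij},R$ are integers, and $F$ denotes the probability that $G_{ij}\le t_j-t_i+r_{ij}$ for all $i<j$. Let $U_l$ be the set of rows with label $l$, and let $k_j$ be the number of columns with label at most $j$.

We follow the $m$ starting points together by using heights in $\Z^m$, with coordinates indexed by $0,\ldots,m-1$. The symbols $\le,\vee,\wedge$ act coordinatewise, and a scalar stands for a constant vector. For a vector $A$, let $\max A$ and $\min A$ be its extreme coordinates and let $\osc A=\max A-\min A$. A \emph{profile} is a sequence $X=(X_1,\ldots,X_N)$ of vectors. It is \emph{ordered} if $X_1\le\cdots\le X_N$. We set $\var X=\sum_{k\ge2}\osc(X_k-X_{k-1})$.

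For an ordered profile, let $\pi_kX$ be obtained by replacing $X_i$ with $X_i\vee(X_k+1)$ for all $i\ge k$. On functions, $(\pi_kH)(X)=H(\pi_kX)$. The transition operator of a row and its inverse are
\[
T(z)=\frac{1-zb_1}{1-zb_1\pi_1}\cdots\frac{1-zb_N}{1-zb_N\pi_N},\qquad
T(z)^{-1}=\frac{1-zb_N\pi_N}{1-zb_N}\cdots\frac{1-zb_1\pi_1}{1-zb_1}.
\]
We write $T_U=\prod_{z\in U}T(z)$.

The \emph{source} $\sigma_i$ is the vector whose $i$-th coordinate is $t_i$ and whose other coordinates are $t_i-2R$. The \emph{sink} $\sigma'_j$ has $i$-th coordinate $t_j+r_{ij}$ for $i<j$ and $t_j+R$ for $i\ge j$. Then $G_{ij}\le t_j-t_i+r_{ij}$ is equivalent to $\sigma_i+G_{ij}\le\sigma'_j$. Therefore
\begin{equation}\label{eq:product}
F=(T_{U_1}O_1T_{U_2}O_2\cdots T_{U_m}O_m1)(\sigma_0,\ldots,\sigma_0),
\end{equation}
where
\[
O_jH(X)=1\{X_k\le\sigma_j'\text{ for all }k\le k_j\}\,H(X_1,\ldots,X_{k_j},X_{k_j+1}\vee\sigma_j,\ldots,X_N\vee\sigma_j).
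\]

For any two vectors,
\begin{equation}\label{eq:osc}
\osc\bigl((A\vee B)-A\bigr)+\osc\bigl((A\vee B)-B\bigr)=\osc(A-B).
\end{equation}
So if $X'_k=X_k\vee X'_{k-1}$, then
\[
\osc(X'_k-X'_{k-1})+\osc(X'_k-X_k)\le\osc(X_k-X_{k-1})+\osc(X'_{k-1}-X_{k-1}).
\]
Summing these inequalities shows that $\pi_k$ does not increase $\var X$, and that inserting a source increases it by at most $8R$. All the profiles in \eqref{eq:product} thus belong to
\[
\XX=\{X\text{ ordered}:\ \osc X_k\le2R\text{ for all }k,\ \var X\le V\},\qquad V=8mR,
\]
and this stays true if inverse operators are inserted. The fact that $V$ does not depend on the size of the array is what will make admissibility independent of the size.

We use two lemmas, whose proofs are given in Section~\ref{sec:lemmas}. Let $1_{\le Y}(X)$ be the indicator that $X_k\le Y_k$ for all $k$.

\begin{lemma}\label{lem:bethe}
For ordered $X,Y$ there is a rational function $\psi(\zeta_1,\ldots,\zeta_N)$ such that, for every finite sequence $U$ of rows,
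\begin{equation}\label{eq:bethe}
T_U1_{\le Y}(X)=\oint\psi(\zeta)\prod_{k=1}^N\Bigl(\prod_{z\in U}\frac{1-zb_k}{1-z\zeta_k}\Bigr)\frac{d\zeta_k}{2\pi\ii\zeta_k},
\end{equation}
with small counterclockwise circles around $0$. Replacing $Y$ by $Y+1$ multiplies $\psi$ by $\prod_kb_k/\zeta_k$. Moreover, $\psi$ is a finite linear combination of functions
\[
\prod_{k=1}^N\zeta_k^{n_k}\prod_{i\in J_k}(1-\zeta_k/b_i)^{-1},\qquad n_k\le\max X_N-\min Y_1+2\var X+N,
\]
where $J_k\subset\{1,\ldots,N\}$. In particular, the operators $T(z)$ commute.
\end{lemma}

\begin{lemma}\label{lem:local}
Fix $l$ and an integer $M$ larger than the number of rows. Suppose that $H$ is obtained from the function $1$ by successively applying operators $O_s$ with $s\ge l$, $T(z)$ and $T(z)^{-1}$. Suppose also that each row which occurs is applied once as $T(z)$ and, at a later step, once as $T(z)^{-1}$. Then $H(X)=H(X\vee c)$ for $X\in\XX$, where $c=t_l-4R-V-(N+1)M$.
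\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:expansion}]
\emph{Moving all the rows to one place.} Fix $l$. Let $U^-$ and $U^+$ be the rows with labels less than and greater than $l$, and let $U$ be the set of all rows. Let $\mu$ be the subprobability law of the profile in \eqref{eq:product} just before the factor $T_{U_l}$. Put
\[
\nu=\mu T_{U^-}^{-1},\qquad H=T_{U^+}^{-1}O_lT_{U_{l+1}}\cdots T_{U_m}O_m1.
\]
Then $F=\sum_X\nu(X)T_UH(X)$. The function $H$ vanishes unless $X_N\le\sigma'_m$. By Lemma~\ref{lem:local} and M\"obius inversion on a finite poset, it agrees on $\XX$ with a finite sum $\sum_Yg(Y)1_{\le Y}$ over ordered $Y\ge c$.

Rotate the array by $180^\circ$ and change the sign of all heights. This exchanges sources and sinks, and it turns $Y\mapsto\nu(X\le Y)$ into a function of the same kind as $H$. The proof of Lemma~\ref{lem:local} only uses that $\sigma_s$ and $\sigma_s'$ are within $2R$ of $t_s$, so it applies. We get
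\[
\nu(X\le Y)=\nu(X\le Y\wedge c')\quad\text{for }Y\in\XX,\qquad c'=t_{l-1}+4R+V+(N+1)M.
\]
If $\nu$ had atoms that are not $\le c'$, taking $Y$ to be a minimal one would contradict this identity. Hence
\begin{equation}\label{eq:representation}
F=\sum_{X\le c'}\ \sum_{Y\ge c}\nu(X)g(Y)\,T_U1_{\le Y}(X),
\end{equation}
and the sum is finite. Neither $\nu$ nor $g$ depends on the rows in $U_l$. Increasing $t_l,\ldots,t_m$ by one only translates every $Y$ by one.

\emph{Taking residues.} Suppose that the gaps exceed $40mR+2(N+1)M+N$ and that the parameters are multiplicatively independent. Then all the exponents $n_k$ in Lemma~\ref{lem:bethe} are negative. We can expand the circles in \eqref{eq:bethe} to infinity, meeting simple poles at the points $1/z$ and $b_k$. As a function of $t_l-t_{l-1}$, the result is a linear combination of the powers $(\prod_kb_k/\zeta_k)^{t_l-t_{l-1}}$, where each $\zeta_k$ is one of those points.

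Each base $\prod_kb_k/\zeta_k$ is a monomial with the same total degree in the row and column parameters. Row exponents are at least $0$ and column exponents are at most $1$. Transposing the array gives the other two inequalities, so only the exponents $0$ and $1$ occur. Call a line active at level $l$ if its exponent is $1$. Since this holds for each $l$, $F$ is a linear combination of products of such powers, one for each level.

A row $z\in U_l$ that is not active at level $l$ enters its term only through the factor
\begin{equation}\label{eq:inactive}
\prod_k\frac{1-zb_k}{1-z\zeta_k}=\frac{\prod_{b_k\text{ active at }l}(1-zb_k)}{\prod_{z'\text{ active at }l}(1-z/z')}.
\end{equation}
It is therefore inactive at every level.

Next, let $z\in U_l$ and suppose that $l\le j<j'$ or $j'<j\le l$. Insert $T(z)^{-1}$ next to $T_{U_j}$ in \eqref{eq:product}. By \eqref{eq:representation} at level $j$, each term in which $z$ is inactive at $j$ is multiplied by a nonzero number. We can also derive \eqref{eq:representation} at level $j'$ for the modified product. There the row $z$ has already been inverted, so $U$ is replaced by $U\setminus\{z\}$, and no term has $z$ active at $j'$. Thus the levels at which a row is active form an interval containing its label, or the empty set. The same holds for columns by transposition.

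\emph{Exponential weights.} Take generic real $w$ with positive rates. Give line $a$ the parameter $e^{-\theta\eps_aw_a}$, divide $t$, $r$ and $R$ by $\theta$, round them, and let $\theta\downarrow0$. The probability converges to $F(w,t)$, and admissibility implies our condition on the gaps for small $\theta$. The coefficients converge too, because they are recovered from finitely many values of $t$ by a linear system with invertible limit. The limiting system also gives their meromorphic continuation. This proves \eqref{eq:expansion}, and \eqref{eq:inactive} becomes (a).

\emph{The last assertion in} (b). Choose generic real parameters close to the following values. Rows have parameter $-1$ if their label is less than $j$, and $0$ otherwise. Columns have parameter $0$ if their label is less than $j$, and $-1$ otherwise. At these values, the cells with negative rate lie in the rectangle of $G_{0,j-1}$. Their weights stay bounded when $t_j-t_{j-1}\to\infty$ with the other gaps fixed. So the exponential growth rate of $|F|$ in this gap is at most a number that we can make arbitrarily small. If $Z_P\ne0$, it follows that at level $j$ the active rows with label less than $j$ are no more numerous than the active columns with label at least $j$. By balance, at most half of the active lines have label less than $j$. The other inequality follows by rotation.
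\end{proof}

\subsubsection{Proofs of the lemmas}\label{sec:lemmas}
The first proof is a coordinate Bethe ansatz, in the spirit of \cite{Sch} and of its multi-species version \cite{TW}. The braid identity in it is the tropical form of Lusztig's change of variables; see \cite{BFZ}.

\begin{proof}[Proof of Lemma~\ref{lem:bethe}]
Consider functions on all profiles, ordered or not. Displaying only the arguments in positions $k$ and $k+1$, define
\[
A_k\varphi(X,X')=\sum_{s\in\Z}\Bigl(\frac{b_k}{b_{k+1}}\Bigr)^{s}\Bigl[\varphi\bigl(X+s,(X'-s)\vee X\bigr)-\varphi\bigl(X+s,(X'-s)\vee(X-1)\bigr)\Bigr].
\]
Only $s>\min(X'-X)$ contribute. Say that $\varphi$ has \emph{exponents} $\zeta$ if, for every $k$, adding $1$ to $X_k$ multiplies $\varphi$ by $\zeta_k/b_k$. For such $\varphi$ and small $\zeta$, the series converges, and $A_k\varphi$ has the exponents $\zeta_k$ and $\zeta_{k+1}$ exchanged.

\emph{The braid relation.} Let $\kappa_k(s)$ replace $X_{k+1}$ by $X_{k+1}\vee(X_k+s)$. If $|\zeta_k|>|\zeta_{k+1}|$, then
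\[
A_k\varphi=(1-\zeta_k/\zeta_{k+1})\sum_{s\in\Z}(\zeta_k/\zeta_{k+1})^s\,\varphi\circ\kappa_k(s).
\]
One checks that $\kappa_k(s_1)\kappa_{k+1}(s_2)\kappa_k(s_3)=\kappa_{k+1}(s_1')\kappa_k(s_2')\kappa_{k+1}(s_3')$ with
\[
s_2'=s_1\vee s_3,\qquad s_1'+s_2'=s_2+s_3,\qquad s_2'+s_3'=s_1+s_2.
\]
This is a bijection of $\Z^3$, and it matches the weights in the two triple sums. Thus $A_kA_{k+1}A_k=A_{k+1}A_kA_{k+1}$ when $|\zeta_k|>|\zeta_{k+1}|>|\zeta_{k+2}|$, and in general by rational continuation. Distant $A_k$ commute. So each permutation defines a product of the $A_k$ through any reduced word. Let $\mathcal A$ be the sum of these $N!$ products, and put
\[
\varphi(X)=\prod_{k}\frac{(\zeta_k/b_k)^{\max(X_k-Y_k)}}{1-\zeta_k/b_k},\qquad\psi=\mathcal A\varphi(X).
\]
The claim about $Y+1$ is clear.

\emph{The form of $\psi$.} We have $\mathcal A=\sum_{j=1}^NA_{j-1}\cdots A_1\mathcal A'$, where $\mathcal A'$ is the same sum for the positions $2,\ldots,N$. The product $A_{j-1}\cdots A_1$ evaluates a function at the profiles
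\begin{equation}\label{eq:sweep}
(X_1+s_2,W_2,\ldots,W_j,X_{j+1},\ldots,X_N),\qquad W_k=(X_k+s_{k+1}-s_k)\vee(X_{k-1}-\iota_k),
\end{equation}
where $\iota_k\in\{0,1\}$, $s_{j+1}=0$ and $s_k>s_{k+1}+\min(X_k-X_{k-1})$. When it acts on $\mathcal A'\varphi$, the terms with $s_k>s_{k+1}+\max(X_k-X_{k-1})$ form a geometric series with ratio $\zeta_1/b_k$. Replace that series by its first term divided by $1-\zeta_1/b_k$. Finitely many terms remain, and in each of them $X_1+s_2\le X_j+\var X+N$.

Let $\Xi(X)=\max_k[\max X_k+\sum_{i>k}\osc(X_i-X_{i-1})]$. The vector $W_k-X_{k-1}$ has a nonpositive coordinate, so $\max W_k\le\max X_{k-1}+\osc(W_k-X_{k-1})$. By \eqref{eq:osc},
\[
\osc(W_k-X_{k-1})+\osc(X_k-W_k)=\osc(X_k-X_{k-1}).
\]
Hence neither $\Xi$ nor $\var$ increases when we pass from $X$ to the last $N-1$ entries of \eqref{eq:sweep}. This does not require $X$ to be ordered, so we can iterate. An ordered profile has $\Xi(X)\le\max X_N+\var X$, which gives the stated form of $\psi$.

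In this procedure the entries are permuted and displaced by amounts bounded in terms of $N$ and $\max_k\osc X_k$. If these oscillations are bounded and $X_N$ is large, each term has some $n_k\ge1$, and the integral in \eqref{eq:bethe} vanishes.

\emph{The evolution equation.} If $X'\ge X-1$, then
\[
(1+A_k)\varphi(X,X')=(1+A_k)\varphi(X,X'\vee X)
\]
for any function $\varphi$ for which the series converges. Indeed, the terms with $s\ge1$ agree, and the term $s=0$ accounts for the difference of the first summands. Call a profile \emph{almost ordered} if $X_i\ge X_k-1$ whenever $i>k$. Since $1+A_k$ is a left factor of $\mathcal A$ for every $k$, a function $\mathcal A\varphi$ takes the same value at an almost ordered profile and at its running maximum.

In the expansion of $T(z)^{-1}$, the term indexed by a set of positions adds $1$ at those positions and then takes the running maximum. So on ordered profiles, $T(z)^{-1}$ multiplies $\psi$ by $\prod_k(1-z\zeta_k)/(1-zb_k)$. In other words, it removes the row $z$ from the right-hand side of \eqref{eq:bethe}. We may apply $T(z)$ to this identity, because the integral vanishes for large $X_N$. It remains to treat $U=\varnothing$.

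\emph{The initial condition.} The integral of $\varphi$ is $1_{\le Y}$, so we must show that $\mathcal A1_{\le Y}=1_{\le Y}$ on ordered profiles. We use induction on $N$. The term $j=1$ gives $1_{\le Y}$. For $j\ge2$ and ordered $X$, we have $s_2>\cdots>s_j\ge1$ and $X_{k-1}-1\le W_k\le X_k$. The last $N-1$ entries of \eqref{eq:sweep} are therefore almost ordered. As $Y$ is ordered, the induction hypothesis gives $\mathcal A'1_{\le Y}=1_{\le Y}$ there. This indicator vanishes unless $X_1+s_2\le Y_1$, and then $X_1\le Y_2$. So it does not depend on $\iota_2$, and the terms with $\iota_2=0$ and $\iota_2=1$ cancel.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Put $h=t_l-2R$ and $X_{N+1}=\infty$. Let $T_j(z)$ be the row operator for the first $j$ columns alone. Let $T_{>j}(z)$ be the product of the factors of $T(z)$ with $k>j$; it and its inverse only raise $X_{j+1},\ldots,X_N$. At a profile with $X_j+1\le X_{j+1}$,
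\begin{equation}\label{eq:split}
T_j(z)^{-1}T(z)=T_{>j}(z),\qquad T(z)^{-1}=T_{>j}(z)^{-1}T_j(z)^{-1}.
\end{equation}
For a set $U$ of rows, call $H$ \emph{$U$-good} if, for every $j$, the function $\prod_{z\in U}T_j(z)^{-1}H$ does not depend on $X_1,\ldots,X_j$ in the region $X_j+M\le X_{j+1}\wedge h$.

The function $1$ is $\varnothing$-good. By \eqref{eq:split}, $T(z)$ maps $U$-good functions to $(U\cup\{z\})$-good functions, and $T(z)^{-1}$ does the reverse. We claim that $O_s$ preserves $U$-good functions for $s\ge l$. Note that $\sigma_s,\sigma_s'\ge h$. If $j\le k_s$, the indicator in $O_s$ does not depend on $X_1,\ldots,X_j$ in the region, and the source only raises later entries. If $j>k_s$, the indicator equals $1$ and $X_{k_s+1},\ldots,X_j$ are all replaced by $\sigma_s$. Then $T_j(z)^{-1}$ acts as $T_{k_s}(z)^{-1}$, and we use the hypothesis on $H$ at the index $k_s$. This proves the claim. So the function in the lemma is $\varnothing$-good.

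Let $X\in\XX$, and let $j_0$ be the last index for which $X_{j_0}\ge c+M$ fails. If there is none, then $X=X\vee c$. Otherwise let $j\ge j_0$ be the first index with $X_j+M\le X_{j+1}$. For $j_0\le k<j$ we have $\max(X_{k+1}-X_k)\le M+\osc(X_{k+1}-X_k)$. Hence
\[
\max X_j\le c+2R+V+NM=h-M.
\]
Both $X$ and $X\vee c$ lie in the region for this $j$, and they agree after position $j$.
\end{proof}

\subsection{Properties of the coefficients}\label{sec:coefficients}
For lines $a,b$ of a pattern, put $\beta(a,b)=1_{j_b\in I_a}-1_{i_b\in I_a}-1_{l_a\in I_b}$ if $b$ is active, and $\beta(a,b)=0$ otherwise. Define
\[
\NN_P(w)=\prod_{a\ne b}(w_a-w_b)^{\eps_a\eps_b\beta(a,b)},\qquad E_P=Z_P/\NN_P.
\]
By Proposition~\ref{prop:expansion}(a), inactive lines do not affect $E_P$. For balanced $P$ we have $\sum_b\eps_b\beta(a,b)=0$ and $\beta(a,a)=0$, so $\NN_P$ is homogeneous of degree zero.

Let $\row_l(i,j)$ and $\col_l(i,j)$ be commuting symbols for a row and a column with label $l$ and state $(i,j)$. An inactive line has symbol $1$. For monomials $Q_1,\ldots,Q_h$ in these symbols, the \emph{bracket} $\langle Q_1(w_1)\cdots Q_h(w_h)\rangle$ is $E_P$, where $P$ has one line for each symbol and the lines from $Q_a$ have parameter $w_a$. We extend it multilinearly to polynomials, and call $Q_a(w_a)$ a \emph{slot}. Put $x_0=y_0=1$ and
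\begin{gather*}
x_s=\row_1(0,s),\qquad y_s=\col_1(0,s),\qquad D_l=\sum_{s=0}^{l-1}x_sy_s,\\
\rho_l^+=-\row_l(0,m)\col_m(0,m),\qquad\rho_l^-=-\col_l(0,m)\row_m(0,m).
\end{gather*}
A bracket is \emph{standard} if each of its slots is one of $x_s,y_s$ with $1\le s\le m$, or one of $D_l,\rho_l^\pm$ with $2\le l\le m$. A label $l$ is \emph{interior} if $1<l<m$.

\begin{lemma}\label{lem:relations}\leavevmode
\begin{enumerate}
\item[(i)] $E_P$ is holomorphic, except possibly for simple poles at $w_a=w_b$ where $a$ is a row, $b$ is a column, and both have interior labels.
\item[(ii)] Inside any one slot we may use the identities
\[
\row_l(i,j)=y_ix_j\rho^+_l,\qquad\col_l(i,j)=x_iy_j\rho_l^-,\qquad D_l\rho_l^\pm=1,\qquad D_{m+1}=0.
\]
\item[(iii)] Suppose that a nonzero standard bracket has $a_s$ slots $x_s$, $a_s'$ slots $y_s$, $d_l$ slots $D_l$, and $e_l$ slots $\rho_l^+$ or $\rho_l^-$. Then $a_s=a_s'$, and
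\[
0\le\sum_{l\ge j}(e_l-d_l-a_l)\le a_{j-1}\qquad\text{for }2\le j\le m.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Near any point $w$, group the terms of \eqref{eq:expansion} according to their exponential in $t$ at that point. The sum of each group is holomorphic, since it can be isolated from the entire function $F$ by a differential operator in $t$ with holomorphic coefficients.

\emph{Distinct parameters.} Add rows with generic parameters. The terms in which the new rows are all inactive form a union of groups. By Proposition~\ref{prop:expansion}(a), the sum \eqref{eq:expansion} therefore stays holomorphic when its terms are multiplied by any product of generic values of the functions $g_{P,l}(z)=\prod_{a:\,l\in I_a}(z-w_a)^{-\eps_a}$. If the $w_a$ are distinct, these functions determine $P$, so such products span all functions of $P$. Hence each $Z_P$ is holomorphic where the parameters are distinct.

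\emph{One coincidence.} Let $S_a=\{0,\ldots,l_a-1\}$, with $i_a$ replaced by $j_a$ if $a$ is active. Put $\delta=w_a-w_b$. The order of $\NN_P$ at $\delta=0$ is
\[
\eps_a\eps_b\bigl(|S_a\cap S_b|-\min(l_a,l_b)\bigr).
\]
At a generic point of $\delta=0$, a group consists of the patterns that agree on all other lines and have the same function $\eps_a1_{S_a}+\eps_b1_{S_b}$. Up to a common nonzero factor, its sum is
\begin{equation}\label{eq:group}
\sum_PZ_P\prod_{s\in S_a}e^{-\eps_a\delta t_s}.
\end{equation}

Suppose that $\eps_a=\eps_b$ and $l_a\le l_b$. The members of a group are distinguished by the sets $S_a\setminus S_b$, which have a common size $p\le2$. Remove the factors with $s\in S_a\cap S_b$, and differentiate in the $t_s$ for $s$ in one of these sets. This gives $Z_P=O(\delta^{-p})$, so $E_P$ is regular.

Suppose that $\eps_a\ne\eps_b$. Then \eqref{eq:group} is $O(\delta)$, because $F$ vanishes at $\delta=0$. The members are distinguished by $S_a\cap S_b$, of common size $p$, and also by the complement of $S_a\cup S_b$, of size $p'=m+1-l_a-l_b+p$. The same argument gives $Z_P=O(\delta^{1-p})$ and $Z_P=O(\delta^{1-p'})$. So $E_P$ is regular if one of the two labels is $1$ or $m$. If both lines have state $(0,m)$, then in each member of the group they are both inactive or have a common state $(i,j)$, which contributes $e^{-\eps_a\delta(t_j-t_i)}$. Differentiating in $t_0$ and $t_m$ shows that $E_P$ has at most a simple pole.

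\emph{The relations.} Let $a$ be a row with label $1$, so that $S_a=\{s\}$ and its symbol is $x_s$. In a group with several members, $S_b=S\setminus\{s\}$ if $b$ is a row and $S_b=S\cup\{s\}$ if $b$ is a column, for a fixed set $S$. In both cases \eqref{eq:group} vanishes to higher order than $\NN_P$. The factors of $\NN_P$ that involve other lines have the same product for all members at $\delta=0$. Hence $\sum_P(-1)^{\beta(a,b)}E_P=0$ there. Here $\beta(a,b)=-1$ if $b$ is active with $i_b\le s<j_b$, and $\beta(a,b)=0$ otherwise. For $i,i'<l\le j,j'$ we obtain, inside one slot,
\begin{align}
x_j&=\sum_{i<l}x_i\row_l(i,j),& x_j\row_l(i,j')&=x_{j'}\row_l(i,j),\label{eq:rel1}\\
x_i&=-\sum_{j\ge l}x_j\col_l(i,j),& x_i\col_l(i',j)&=x_{i'}\col_l(i,j).\label{eq:rel2}
\end{align}
These have the form of Pl\"ucker relations. They also hold with rows and columns exchanged. They remain valid when other parameters coincide, provided that no row and column with interior labels meet.

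The first relation in \eqref{eq:rel2} with $i=0$ gives $D_{m+1}=0$ for $l=1$, and $x_m\col_m(0,m)=-1$ for $l=m$. The transpose of the second gives $\row_l(i,j)=y_i\row_l(0,j)$. By the second relation in \eqref{eq:rel1},
\[
\row_l(0,j)=-\col_m(0,m)\,x_m\row_l(0,j)=x_j\rho_l^+.
\]
The first relation in \eqref{eq:rel1} with $j=m$ now reads $x_m=x_mD_l\rho_l^+$, and $x_m$ is invertible. Columns are treated in the same way, which proves (ii). By (ii), every $E_P$ can be rewritten so that all lines with interior labels have state $(0,m)$. This completes the proof of (i).

\emph{The inequalities.} Balance gives $a_s=a_s'$. Give a line that is active at level $j$ the score $\frac12$ if its label is less than $j$, and $-\frac12$ otherwise. The score of $x_sy_s$ is $1_{s\ge j}$, that of $\rho_l^\pm$ is $-1_{l\ge j}$, and each term of $D_l=-\sum_{s\ge l}x_sy_s$ scores at least $1_{l\ge j}$. By Proposition~\ref{prop:expansion}(b), a positive total score forces $E_P=0$. This is the lower bound in (iii).

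Now give a line that is active at level $j-1$ the score $\frac12$ if its label is at least $j$, and $-\frac12$ otherwise. Then $x_sy_s$ scores $-1_{s\ge j-1}$, $\rho^\pm_l$ scores $1_{l\ge j}$, and each term of $D_l=\sum_{s<l}x_sy_s$ scores at least $-1_{l\ge j}$. This gives the upper bound.
\end{proof}

\subsection{Verification of the formula}\label{sec:verification}
Let $\alpha_a=1_{\{i_a\}}-1_{\{j_a\}}\in\Z^{\{0,\ldots,m\}}$. From the definitions,
\begin{equation}\label{eq:cauchy}
\Psi_\bn(w)=\pm E_{P(\bn)}(w)\prod_{a<b}(w_a-w_b)^{\eps_a\eps_b\,\alpha_a\cdot\alpha_b}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
We may assume that the $q_b$ are generic. Integrate the variables in decreasing order of $i_a$. Attach to each line $b$ a set $S_b$, initially $\{0,\ldots,l_b-1\}$, and replace $i$ by $j$ in it whenever a variable of type $(\eps_b,i,j)$ takes a residue at $q_b$.

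By \eqref{eq:cauchy} and Lemma~\ref{lem:relations}(i), two variables on the same contour have no mutual pole. When we integrate a variable of type $(\eps,i,j)$, its only poles inside the contour are thus at the points $q_b$ with $\eps_b=\eps$. The order of the integrand at $q_b$ is at least $1_{j\in S_b}-1_{i\in S_b}$. So the poles are simple, and they occur only when $i\in S_b$ and $j\notin S_b$. Each residue increases the sum of the elements of $S_b$, so at most $m^2$ variables are placed at one point. This proves the last claim of the theorem.

Let $m_b(l)$ be the number of variables placed at $q_b$ with $i_a<l\le j_a$. We call the array $(m_b(l))$ a generalized pattern; an ordinary pattern has $m_b=1_{I_b}$. Both sides of \eqref{eq:finite} are holomorphic in $q$, and both are finite sums of the exponentials
\[
\exp\Bigl(-\sum_{b,l}\eps_bq_bm_b(l)(t_l-t_{l-1})\Bigr)
\]
with meromorphic coefficients. On both sides, an additional inactive line with sign $\eps$, label $l$ and parameter $z$ multiplies the coefficient by $\prod_b(z-q_b)^{-\eps\eps_bm_b(l)}$.

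Call a generalized pattern \emph{basic} if $m_b(l)=0$ whenever $l<l_b$. The first variable placed at $q_b$ has $i_a<l_b$, and later ones have no larger $i_a$. So in a basic pattern each $q_b$ receives at most one variable, and that variable has $i_a=l_b-1$. There are $\bn!$ ways to assign the variables. The factors coming from the $f_l$ cancel the product in \eqref{eq:Psi} and supply the factors for the inactive lines. Hence the two sides have the same coefficient for each basic pattern.

Suppose that some coefficient differs, for some family of lines. Choose the family and the generalized pattern so as to minimize $\sum_{b,l}l_bm_b(l)$. The pattern is not basic, so $m_b(l)>0$ for some $b$ and some $l<l_b$. Add an inactive line with sign $\eps_b$, label $l$ and parameter $z$. In the difference of the two sides, the coefficient of the resulting pattern has a pole at $z=q_b$. The difference is holomorphic, so another pattern with a nonzero coefficient must have the same exponential at $z=q_b$. That pattern is obtained by moving a nonzero part of $m_b$ to the new line. It has a smaller value of the minimized sum, which is a contradiction.
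\end{proof}

\section{Scaling limit and the directed landscape}\label{sec:limit}

\subsection{Bounds on the coefficients}\label{sec:bounds}

\subsubsection{Overview of the argument}
In this subsection, constants may depend on $m$ and $r$. Our aim is the following estimate.

\begin{proposition}\label{prop:bound}
Let $m\le4$ and fix $A<\infty$. As $n\to\infty$,
\[
|E_P(\lambda\zeta)|\le e^{o(n^2)},
\]
uniformly over patterns with $n$ lines, $0<\lambda\le n^{1/2}$, and $\zeta$ with $\eps_a\re\zeta_a\ge1$ for all $a$ and $\sum_a|\zeta_a|^3\le An$.
\end{proposition}

Lemma~\ref{lem:relations}(ii) lets us remove slots when variables coincide. We will reach many coincidences by interpolation, at a small cost. This needs a rough bound and a bound on degrees, both proved in Section~\ref{sec:lemmas2}.

\begin{lemma}\label{lem:rough}
A standard bracket has an expansion $E=\sum_{k\ge0}E^{(k)}$, where $E^{(k)}$ is a homogeneous rational function of degree $k$ with no poles except those allowed by Lemma~\ref{lem:relations}(i). Suppose that there are at most $n$ slots, that $0<\lambda\le n$, and that $|\zeta_a-\zeta_b|\ge1$ whenever $a$ is a $\rho^+$ slot and $b$ is a $\rho^-$ slot. Then
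\[
|E^{(k)}(\lambda\zeta)|\le(\lambda/n)^k\exp\Bigl(Cn\sum_a(1+|\zeta_a|)\Bigr).
\]
\end{lemma}

Each component $E^{(k)}$ satisfies Lemma~\ref{lem:relations} separately. It is a polynomial in the variables of the slots $x_s,y_s,D_l$, which we call \emph{polynomial slots}.

\begin{lemma}\label{lem:degree}
Let $m\le4$. The total degree of $E^{(k)}$ in the variables of any $j$ polynomial slots is at most $k+Cj^2$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:bound}]
Here constants may also depend on $A$. By Lemma~\ref{lem:relations}(ii), $E_P$ is a value of a standard bracket with at most $3n$ slots. By Lemma~\ref{lem:rough}, the components with $k>k_0=C'n^2/\log n$ contribute $O(1)$ if $C'$ is large. From now on we truncate every bracket to $k\le k_0$ and regard it as a function of $\zeta$. Apply Lemma~\ref{lem:degree} to groups of $\lceil n/\sqrt{\log n}\,\rceil$ slots. It shows that a truncated standard bracket with at most $3n$ slots has total degree $O(n^2/\sqrt{\log n})$ in its polynomial slots.

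Fix a large $B$. Freeze the slots with $|\zeta_a|>B$. There are $O(n/B^3)$ of them, and their moduli add up to $O(n/B^2)$. For the other slots we take the supremum over the square $|\re\zeta|,|\im\zeta|\le B$, intersected with $\{\pm\re\zeta\ge1\}$ in the case of $\rho^\pm$.

\emph{Merging two families.} Take two families of unfrozen slots, the first consisting of polynomial slots. Call the variables of the second family nodes. By the maximum principle, we may place the $b$-th node on the boundary of the $b/(6n)$-neighborhood of its domain. Nodes $b$ and $b'$ are then at distance at least $|b-b'|/(6n)$, and the $\rho^+$ and $\rho^-$ variables remain at distance at least $1$. Fix the nodes and put $d=\lceil n(\log n)^{-1/4}\rceil$.

Treat the variables of the first family one at a time. For the current variable $\zeta$, choose $d$ nodes $z_1,\ldots,z_d$ that have not been matched yet, and use Hermite's formula
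\[
f(\zeta)=\sum_{b=1}^df(z_b)\prod_{b'\ne b}\frac{\zeta-z_{b'}}{z_b-z_{b'}}+\oint_{|\zeta'|=5B}\frac{f(\zeta')}{\zeta'-\zeta}\prod_{b=1}^d\frac{\zeta-z_b}{\zeta'-z_b}\,\frac{d\zeta'}{2\pi\ii}.
\]
In the $b$-th term, $\zeta$ is matched with $z_b$. In the remainder, it is frozen on the circle of radius $5B$. Stop when the first family is exhausted or fewer than $d$ unmatched nodes remain.

Each Lagrange coefficient is at most $(CBn)^{d-1}/(d-1)!=e^{o(n)}$, and the remainder has norm at most $C^d$. So the total cost of all branches is $e^{o(n^2)}$. The remainder annihilates polynomials of degree less than $d$. By the degree bound, a nonzero branch uses it $O(n^2/(d\sqrt{\log n}))=o(n)$ times. The number of slots left unmatched is therefore at most $o(n)$ plus the difference between the sizes of the families. We freeze these slots.

\emph{Removing the slots.} For each $s$, merge the slots $x_s$ with the slots $y_s$. Since $a_s=a'_s$, only $O(n/B^3)+o(n)$ slots are frozen so far. Replace each matched pair by $D_{s+1}-D_s$, where $D_1=1$ and $D_{m+1}=0$, and expand. This costs a factor $2^{3n}$. By Lemma~\ref{lem:relations}(iii), each nonzero term has $|d_l-e_l|=O(n/B^3)+o(n)$. For each $l$, now merge the slots $D_l$ with the slots $\rho_l^\pm$. The matched pairs equal $1$ and disappear.

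Only frozen slots remain, and they satisfy $\sum_a(1+|\zeta_a|)=O(n/B^2)+o(n)$. Lemma~\ref{lem:rough} gives $|E_P(\lambda\zeta)|\le\exp(Cn^2/B^2+o(n^2))$, with $C$ independent of $B$. Since $B$ is arbitrary, the proposition follows.
\end{proof}

\subsubsection{Proofs of the lemmas}\label{sec:lemmas2}

\begin{proof}[Proof of Lemma~\ref{lem:rough}]
Consider a family of $h\le2n$ lines, with $K$ rows and $N$ columns. Let $\omega_a$ be the total weight on line $a$, so that the exponential in \eqref{eq:F} is $\exp(-\sum_a\eps_aw_a\omega_a)$. On $\mathcal P(t)$ we have $0\le\omega_a\le t_m-t_0+R$.

We saw that $Z_P$ is a finite sum of rational functions times exponentials $e^{c\cdot w}$. Take a generic admissible $t$ with gaps less than $41mR$. The resulting exponentials in \eqref{eq:expansion} are then distinct, so each must come from a vertex of $\mathcal P(t)$. Hence $|c_a|\le C_0$, with $C_0$ independent of the family.

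Let $\Delta=\prod_{a<b}(w_a-w_b)$. The function $\NN_P$ has poles of order at most two between lines of the same sign, and none between lines of opposite signs. By Lemma~\ref{lem:relations}(i), $\Delta^2Z_P$ is entire. By the Paley--Wiener--Schwartz theorem, it is the Laplace transform of a distribution supported in $[-C_0,C_0]^h$.

Now fix an admissible $t$ for which $0$ and the numbers $t_j-t_i$, $i<j$, differ pairwise by more than $2C_0+2$. After multiplication by $\Delta^2$, the terms of \eqref{eq:expansion} are transforms of distributions on disjoint boxes in the variables $\omega_a$. We can isolate the box of $P$ with a product of smooth cutoffs $\chi_a(\omega_a)$ such that $|\chi_a^{(k)}|\le(Cn)^k$ for $k\le6n$. Up to its exponential in $t$, the function $\Delta^2Z_P$ is then the integral over $\mathcal P(t)$ of
\[
\mathcal D\Bigl[\prod_a\chi_a(\omega_a)e^{-\eps_aw_a\omega_a}\Bigr].
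\]
Here $\mathcal D$ is obtained from $\Delta^2\prod_{\text{cells}}(w_a-w_b)$ by substituting $-\eps_a\partial/\partial\omega_a$ for $w_a$. Each of its $h(h-1)+KN$ factors costs at most $Cn(1+|w_a|/n)(1+|w_b|/n)$, and each line occurs in at most $6n$ factors. The row sums are bounded, so the volume of $\mathcal P(t)$ is at most $(C^N/N!)^K\le n^{-KN}e^{CnK}$. Therefore
\[
|\Delta^2Z_P(w)|\le n^{h(h-1)}\exp\Bigl(Chn+C\sum_a|w_a|\Bigr).
\]

Let $\widetilde E$ be $E_P$ multiplied by the $p$ differences $w_a-w_b$ listed in Lemma~\ref{lem:relations}(i). It is entire, and $\Delta^2Z_P/\widetilde E$ is a product of $h(h-1)-p$ differences of variables. On the torus of radius $n$ centered at $w$, the mean of $\log|w_a'-w_b'|$ is at least $\log n$. The submean inequality for $\log|\widetilde E|$ gives
\begin{equation}\label{eq:Etilde}
|\widetilde E(w)|\le n^p\exp\Bigl(Chn+C\sum_a|w_a|\Bigr).
\end{equation}
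The same bound holds for a standard bracket with $h$ slots, since it is a sum of at most $m^h$ patterns with at most $2h$ lines.

Rescaling the weights shows that $Z_P(sw;r)=Z_P(w;sr)$ for $0<s\le1$. For generic $w$ the right-hand side stays bounded as $s\to0$, because it is a fixed linear combination of values of $F$. As $\NN_P$ has degree zero, $\widetilde E$ vanishes to order at least $p$ at the origin. Its Taylor series gives the expansion of $E$. Finally, apply Cauchy's estimate to the coefficient of $s^{k+p}$ in $\widetilde E(s\lambda\zeta)$ on $|s|=n/\lambda$, using \eqref{eq:Etilde}. Dividing by the $p$ differences, each of modulus at least $\lambda$, gives the stated bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:degree}]
Suppose that a monomial of degree $k+M$ in the $j$ chosen variables has a nonzero coefficient. Keep these $j$ slots and this monomial. Among all choices of the other standard slots for which the coefficient in degree $k$ is nonzero, take one with the fewest slots. The coefficient is a homogeneous rational function $\Phi$ of degree $-M$ in the other variables. Let $a_s,a_s',d_l,e_l$ count the other slots. They satisfy Lemma~\ref{lem:relations}(iii) up to errors $O(j)$.

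By minimality and Lemma~\ref{lem:relations}(ii), $\Phi$ vanishes when an $x_s$ and a $y_s$ have the same variable, and when a $D_l$ and a $\rho_l^\pm$ have the same variable. Take $m=4$, so that the interior labels are $2$ and $3$. The denominator of $\Phi$ has degree at most $(e_2+e_3)^2/4$. Hence
\begin{equation}\label{eq:count}
-M\ge a_1a_1'+a_2a_2'+a_3a_3'+d_2e_2+d_3e_3-\tfrac14(e_2+e_3)^2.
\end{equation}
Put $\gamma_i=\sum_{l\ge i}(e_l-d_l-a_l)$. Then $d_l=e_l-\gamma_l-(a_l-\gamma_{l+1})$, and $0\le\gamma_i\le a_{i-1}$ up to $O(j)$. With $e=\max(e_2,e_3)$ and $e'=\min(e_2,e_3)$, it follows that
\[
d_2e_2+d_3e_3\ge e_2^2+e_3^2-a_1e_2-a_2e-a_3e_3-Cje.
\]
Substituting in \eqref{eq:count} and completing squares,
\begin{multline*}
-M\ge\Bigl(a_1-\frac{e_2}2\Bigr)^2+\Bigl(a_2-\frac e2\Bigr)^2+\Bigl(a_3-\frac{e_3}2\Bigr)^2+\frac{(e-e')^2+e'^2}4\\
-Cj(a_1+a_2+a_3+e).
\end{multline*}
The sum of squares is at least $c(a_1+a_2+a_3+e)^2$, so $M\le Cj^2$. For $m<4$ the same computation applies, with the terms belonging to labels that are not interior omitted.
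\end{proof}

\begin{remark}\label{rem:six}
For $m=5$ the form corresponding to \eqref{eq:count} takes negative values. For instance, $a_1=\cdots=a_4=1$, $e_2=e_3=e_4=2$ and $(d_2,d_3,d_4)=(0,1,1)$ give $4+4-9$. So this proof does not extend to six points. It does not show that the series diverges there.
\end{remark}

\subsection{Convergence of the series}\label{sec:convergence}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(K_l,N_l)=(\xi_l,\tau_l)_L-(\xi_{l-1},\tau_{l-1})_L$. For each label $l$, take $K_l$ rows with parameter $L$ and $N_l$ columns with parameter $-L$, and set $t_l-t_{l-1}=(K_l+N_l)/L$. This $t$ is admissible for large $L$. The weights have rate $2L$, and the variables $\LL(p_i;p_j)$ have continuous laws. By Theorem~\ref{thm:DV}, $F$ converges to the left-hand side of \eqref{eq:main}.

Only balanced arrays contribute to \eqref{eq:finite}, so we may normalize $f_l(0)=1$. Then, locally uniformly,
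\[
f_l(w)=e^{-(K_l+N_l)w/L}\frac{(1+w/L)^{N_l}}{(1-w/L)^{K_l}}\longrightarrow e^{(\tau_l-\tau_{l-1})w^3/3+(\xi_l-\xi_{l-1})w^2}.
\]
It remains to bound the terms of \eqref{eq:finite} uniformly in $L$.

\emph{The contours.} For a term with $|\bn|=n$, put $\lambda=\eta n^{1/3}$, where $\eta$ is a small constant. Nonzero terms have $n=O(L^3)$, so $\lambda/L=O(\eta)$. Let $C_i$ be the triangle bounded by $\lambda\Gamma_i$ and the line $\re w=3L-\lambda i$.

Consider $g(z)=\log|(1+z)/(1-z)|-2\re z$. We have
\[
\frac{d}{ds}g(se^{\pm\ii\pi/3})=-2s^2\re\frac1{1-s^2e^{\pm2\ii\pi/3}}<0,
\]
so $g(z)\le-c|z|^3$ on bounded parts of these two rays. Near the rays $|\nabla g(z)|\le C|z|^2$, and for $\re z\ge2$ we have $g(z)\le\log3-4$. On our contours, $\log|f_l(w)|=N_lg(w/L)+O(|w|^2)$, because $K_l-N_l=O(L^2)$. Since $g$ is odd,
\begin{equation}\label{eq:decay}
|f_l(w)|^{\pm1}\le\exp(C+C\lambda^3-c|w|^3)\qquad\text{for }w\in\pm C_i,
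\end{equation}
with constants independent of $L$ and of small $\eta$. Write $w=\lambda\zeta$ and $\Theta=n^{-1}\sum_a|\zeta_a|^3$. The product of the $f_l$ in \eqref{eq:finite} is at most
\begin{equation}\label{eq:weights}
\exp\bigl(Cn+\eta^3n^2(C_1-2c_1\Theta)\bigr).
\end{equation}

\emph{The Cauchy determinants.} By balance, the product in \eqref{eq:cauchy} is, up to sign, a product of $m+1$ Cauchy determinants $\det[(w_a-w_b)^{-1}]$. In the $s$-th one, $a$ ranges over the variables with $\eps_a\alpha_a(s)=1$, and $b$ over those with $\eps_b\alpha_b(s)=-1$. These two families lie on different contours, so $|\zeta_a-\zeta_b|\ge1/2$. The product is therefore at most $e^{O(n\log n)}$.

Let $\Theta_0=(C_1+1)/c_1$ and suppose that $\Theta\le\Theta_0$. At least half of the variables satisfy $|\zeta_a|^3\le2\Theta_0$. So some disc of radius $1/10$ contains $h\ge cn$ variables $\zeta_a$ of one type, where $c$ does not depend on $\eta$. They index $h$ rows, or $h$ columns, of one determinant. Replace these by their successive divided differences. This extracts a Vandermonde factor of size at most $5^{-h(h-1)/2}$, while a divided difference of order $k$ is at most $2^{k+1}$. Thus the product of determinants is at most $e^{-c_2n^2+O(n\log n)}$, with $c_2>0$ independent of $\eta$. We fix $\eta$ so small that $C_1\eta^3<c_2/2$.

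\emph{Summation.} We claim that for large $n$ the integrand is at most
\begin{equation}\label{eq:final}
\exp\bigl(-c_3n^2-c_1\eta^3n^2\Theta\bigr)=e^{-c_3n^2}\prod_ae^{-c_1|w_a|^3}
\end{equation}
for some $c_3>0$. By Lemma~\ref{lem:rough}, we always have $|E_{P(\bn)}|\le\exp(Cn^2(1+\Theta^{1/3}))$. With \eqref{eq:weights}, this proves the claim when $\Theta$ exceeds a large constant $A$. For $\Theta\le A$, Proposition~\ref{prop:bound} gives $|E_{P(\bn)}|\le e^{o(n^2)}$. If $\Theta_0\le\Theta\le A$, the claim then follows from \eqref{eq:weights}. If $\Theta\le\Theta_0$, it follows from the improved bound on the determinants.

There are polynomially many arrays with $|\bn|=n$, so \eqref{eq:final} bounds their total contribution by $Ce^{-cn^2}$, uniformly in $L$. For fixed $\bn$, Lemma~\ref{lem:rough} and \eqref{eq:decay} justify dominated convergence to the corresponding integral over the contours $\eps_a\lambda\Gamma_{i_a}$. Scaling all these contours together to $\eps_a\Gamma_{i_a}$ crosses no pole. This proves \eqref{eq:main} and the bound on its terms.
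\end{proof}

\end{document}
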